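\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\D}{\mathbb D}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sC}{\mathsf C}
\newcommand{\tp}{\tilde\varphi}
\newcommand{\tm}{\tilde\mu}
\newcommand{\id}{\mathrm{id}}

\title{Feigenbaum universality for every real degree\\ and almost every combinatorial type}
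\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Feigenbaum--Coullet--Tresser universality conjecture for even unimodal maps with negative Schwarzian derivative, in every real critical degree $d>1$ and for almost every combinatorial type. For all but a fraction $O(m^{-c})$ of the types of order $m$, the Feigenbaum--Cvitanovi\'c equation has exactly one solution. This solution is hyperbolic with one unstable eigenvalue, and it attracts every infinitely renormalizable map with the same combinatorics. Renormalization also converges exponentially along arbitrary sequences of these types, and the parameter scaling law holds in the family $1-\mu|x|^d$. Finally, the two universal constants obey the asymptotic relation $\lambda|\alpha|^d\to(2d-2)/(2d-1)$ predicted in the physics literature. The proof uses neither quasiconformal deformations nor a computer. It does not cover the remaining types, among them period doubling.
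\end{abstract}

\section{Introduction}

We study the renormalization of even unimodal maps whose critical point has an arbitrary real degree $d>1$. The number $d$ is fixed throughout the paper.

\begin{definition}
Let $\U$ be the set of maps $f(x)=\varphi(|x|^d)$, defined on an interval $[-\beta,\beta]$ with $\beta=\beta(f)\ge1$, such that
\begin{itemize}
\item $\varphi$ is of class $C^3$ on $[0,\beta^d]$ and $\varphi'<0$;
\item $f(0)=1$ and $f(\beta)=-\beta$;
\item the Schwarzian derivative $Sf$ is negative away from $0$.
\end{itemize}
\end{definition}

The model family is $q_\mu(x)=1-\mu|x|^d$, $1\le\mu\le2$. A word $w=w_1\dots w_{m-1}$ in the letters $\sL$ (negative) and $\sR$ (positive) is \emph{admissible of order $m$} if $w\sC$ is a maximal sequence in the sense of kneading theory \cite{CE,MT}. These words are the sign patterns of $f(0),\dots,f^{m-1}(0)$ for unimodal maps whose critical point has period $m$. Their number is $(1+o(1))2^{m-1}/m$, see \cite{Br}.

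\begin{definition}
Let $w$ be admissible of order $m$, and put $\alpha=f^m(0)$. The map $f\in\U$ is \emph{renormalizable of type $w$} if $\alpha\ne0$ and there is an interval $I=[-r,r]$ such that
\begin{itemize}
\item for $0<j<m$, the interval $f^j(I)$ misses the interior of $I$ and lies on the side $w_j$ of it;
\item $f^m(I)\subset I$ and $f^m(r)=-r\operatorname{sgn}\alpha$.
\end{itemize}
We take the smallest such $r$ and set
\[
\cR_wf(x)=\alpha^{-1}f^m(\alpha x),\qquad |x|\le r/|\alpha|.
\]
\end{definition}

Then $\cR_wf\in\U$, and $\cR_wf=f$ is the Feigenbaum--Cvitanovi\'c equation of type $w$. If the construction can be repeated forever, $f$ is \emph{infinitely renormalizable}. It then has a sequence of types $w^0,w^1,\dots$, and we write $\cR^nf$ for its $n$-th renormalization.

The universality conjecture of Feigenbaum and Coullet--Tresser \cite{F,CT}, in its general form, concerns every degree and every type. It asserts that $\cR_w$ has a unique fixed point, that this point is hyperbolic with one unstable direction, and that it governs the small scale geometry in both phase and parameter space. The conjecture is a theorem when $d$ is an even integer. For other degrees $|x|^d$ is not a holomorphic branched covering, and the known proofs do not apply. We prove it in every degree for the following types.

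\begin{definition}\label{def:regular}
Let $0<\theta<1$. Let $w$ be an admissible word of order $m$ which begins with $\sR\sL^k\sR$, and put $g=\lfloor\theta k\rfloor$. We call $w$ \emph{$\theta$-regular} if
\begin{itemize}
\item[(W1)] the block $w_1\dots w_{k+g}$ occurs only once in $w$;
\item[(W2)] the block $\sL^g$ occurs neither in $w_{k+2}\dots w_{k+2g+1}$ nor in the last $2k$ letters of $w$;
\item[(W3)] $m\ge k^3$.
\end{itemize}
\end{definition}

Write $\D_\rho=\{X\in\mathbb C:|X|<\rho\}$. Let $\A$ be the affine Banach space of bounded holomorphic functions $\varphi$ on $\D_3$ which are real on the real axis and satisfy $\varphi(0)=1$. We let $\cR_w$ act on $\varphi$ through $f(x)=\varphi(|x|^d)$.

\begin{theorem}[Uniqueness and hyperbolicity]\label{thm:main}
For every real $d>1$ there are $\theta>0$ and $k_0$ such that the set $\W$ of $\theta$-regular words with $k\ge k_0$ has the following properties.
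\begin{enumerate}
\item[(i)] $\W$ contains all but a fraction $O(m^{-\theta/4})$ of the admissible words of order $m$.
\item[(ii)] For $w\in\W$, the operator $\cR_w$ has exactly one fixed point $f_w(x)=\varphi_w(|x|^d)$ in $\U$. The function $\varphi_w$ is holomorphic on $\D_4$, where it differs from an affine function by at most $e^{-\sqrt m}$.
\item[(iii)] $\cR_w$ is real analytic near $\varphi_w$ in $\A$, with compact derivative. The spectrum of $D\cR_w(\varphi_w)$ consists of a simple real eigenvalue $\lambda_w>1$ and a subset of the disk of radius $e^{-\sqrt m}$.
\item[(iv)] With $\alpha_w=f_w^m(0)$, we have, uniformly for $w\in\W$,
\[
\lambda_w|\alpha_w|^d\longrightarrow\frac{2d-2}{2d-1}\qquad\text{as }k\to\infty .
\]
\end{enumerate}
\end{theorem}

The second theorem gives the global picture. It requires no bound on the orders of the types.

\begin{theorem}[Universality]\label{thm:univ}
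Let $d>1$ and let $\W$ be as above.
\begin{enumerate}
\item[(i)] Let $f,\hat f\in\U$ be infinitely renormalizable with the same types $w^j$, of orders $m_j$, all but finitely many of which lie in $\W$. Write $\cR^nf=\varphi_n(|x|^d)$ and $\cR^n\hat f=\hat\varphi_n(|x|^d)$. Then
\[
\|\varphi_n-\hat\varphi_n\|_{C^2[0,1]}\le C(f,\hat f)\prod_{j<n}e^{-\sqrt{m_j}} .
\]
\item[(ii)] Every sequence in $\W$ is the sequence of types of $q_\mu$ for exactly one $\mu$.
\item[(iii)] Let $w\in\W$, and let $\mu^{(\infty)}$ be the parameter with types $w,w,\dots$. For each $n$ there is a unique $\mu^{(n)}$ such that $q_{\mu^{(n)}}$ is $n$ times renormalizable of type $w$ and $\cR^nq_{\mu^{(n)}}(1)=-1$. The sequence $\lambda_w^n(\mu^{(n)}-\mu^{(\infty)})$ has a finite nonzero limit.
\end{enumerate}
\end{theorem}

The proof runs as follows. Real a priori bounds put all deep renormalizations in a class of maps with bounded nonlinearity. In this class, a long initial run $\sL^k$ forces the critical value to lie close to the end of the interval. Conditions (W1) and (W2) keep the orbits of type $w$ far enough from the critical point that every step expands the hyperbolic metric of $(-\beta,\beta)$. This has two consequences. The critical orbit depends transversally on the parameter, and the renormalized map is extremely close to the family $q_\mu$. We then solve backwards for the parameter and forwards for the shape of the map. In these variables renormalization becomes a contraction, uniformly over $\W$.

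\begin{remark}[What is not proved]
The conjecture for \emph{all} types is not settled here. The set $\W$ contains no type of small order, and no type whose critical orbit is strongly recurrent. The constants $\theta$ and $k_0$ depend on $d$, and we have not computed them.
\end{remark}

\begin{remark}[The words $\sR\sL^{m-2}$]\label{rem:EEW}
These words are not regular, but for large $m$ they can be added to $\W$ in both theorems; see the end of Section~\ref{sec:results}. For $d=2$ the limit in Theorem~\ref{thm:main}(iv) is $2/3$. The validated constants of \cite{BGM} give $\lambda\alpha^2\approx0.642,\ 0.651,\ 0.661$ for $m=3,4,5$.
\end{remark}

\subsection{Earlier work}

For $d=2$, Lanford \cite{La} constructed the period doubling fixed point with computer assistance. Breden, Gonzalez and Mireles James \cite{BGM}, whose paper is our starting point, validated fixed points and their constants for orders $m\le10$ in degree $2$ and $m\le3$ in degree $4$. The general theory for even $d$ is due to Sullivan \cite{Su}, McMullen \cite{Mc}, Lyubich \cite{Ly1,Ly2} and Avila and Lyubich \cite{AL}. It relies on quasiconformal deformations of polynomial-like maps.

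For arbitrary real $d>1$, Martens \cite{Ma} proved that fixed points of every type exist, and Epstein \cite{Ep} constructed $m$-tupling fixed points by means of Herglotz functions. Neither approach gives uniqueness or hyperbolicity. These have been obtained by perturbing the degree. Collet, Eckmann and Lanford \cite{CEL} treated period doubling locally for $d$ close to $1$. Cruz and Smania \cite{CS} and Gorbovickis and Yampolsky \cite{GY} treated degrees close to an even integer; in \cite{GY} the allowed distance depends on the finite set of types considered. Theorems~\ref{thm:main} and~\ref{thm:univ} place no restriction on the degree.

The closest antecedent of our method is the work of Eckmann, Epstein and Wittwer \cite{EEW}. For $d=2$ and large $m$ they found a fixed point of type $\sR\sL^{m-2}$ near the quadratic family, together with the asymptotics of its constants. The idea that a long combinatorics makes the renormalization almost a pure power is theirs, and it also appears in \cite{Ly2}. The limit in Theorem~\ref{thm:main}(iv) was derived heuristically for general $d$ in \cite{DK}. The use of slow recurrence near the full map, and of a transversality sum, goes back to Benedicks and Carleson \cite{BC} and Tsujii \cite{Ts}. Monotonicity of the kneading sequence of $q_\mu$ for all $d>1$ is the subject of the recent preprint \cite{BR}; we do not use it.

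\medskip
Section~\ref{sec:setup} introduces the classes of maps we work with. Section~\ref{sec:apriori} contains the estimates along orbits of type $w$. In Section~\ref{sec:fixed} renormalization is rewritten as a contraction, and the required bounds are proved in Section~\ref{sec:bounds}. Section~\ref{sec:eigen} treats the spectrum, and Section~\ref{sec:results} completes the proofs. The real bounds and the counting of regular words are in the appendix.

\section{Setup}\label{sec:setup}

We use two standard facts about a diffeomorphism $F$ with $SF<0$ on an open interval $T$ \cite[Chapter IV]{dMvS}.
\begin{itemize}
\item[(S1)] If $J\subset T$ is an interval and $T_-,T_+$ are the components of $T\setminus J$, then $F$ does not decrease the cross-ratio $|T||J|/(|T_-||T_+|)$. In particular $F$ does not contract the hyperbolic metric, whose density on $(a,b)$ is $(b-a)/((x-a)(b-x))$.
\item[(S2)] (Koebe) $|F''(x)|/F'(x)^2\le2/\operatorname{dist}(F(x),\partial F(T))$.
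\end{itemize}

For $B\ge2$ put $\gamma=1+1/B$. Let $\K$ be the set of $f\in\U$ such that
\[
\beta\le B,\qquad |\varphi''/\varphi'|\le B,\qquad f(x)+\beta\ge\gamma(x+\beta)\quad\text{for }-\beta\le x\le0 .
\]

\begin{proposition}[Real bounds]\label{prop:real}
There is $B=B(d)$ such that, for every infinitely renormalizable $f\in\U$, we have $\cR^nf\in\K$ for all large $n$.
\end{proposition}

This is a form of Sullivan's real bounds. We prove it in Appendix~\ref{app:real}, because we need $B$ to be independent of the types. Fix this $B$. From now on $c$, $C$ and implied constants are positive and depend only on $d$. There is $\Lambda=\Lambda(d)\ge2$ such that every $f\in\K$ satisfies
\begin{equation}\label{eq:K}
\begin{gathered}
\gamma(\beta-|x|)\le\beta+f(x)\le\Lambda(\beta-|x|),\qquad c|x|^d\le1-f(x)\le C|x|^d,\\
c\le|\varphi'|\le C,\qquad |f'|\le\Lambda,\qquad |f''(x)/f'(x)|\le C/|x| .
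\end{gathered}
\end{equation}
In particular $f$ maps $[-1,1]$ into itself. We set
\[
\theta=\frac{\log\gamma}{5(2d-1)\log\Lambda}.
\]

Next we describe a neighborhood of the model family. Let
\[
\cH=\{h\in C^3[0,2]:\ h(0)=0,\ h(1)=1,\ |h''|\le\epsilon,\ |h'''|\le\epsilon\},\qquad \Omega=[2-\nu,2]\times\cH .
\]
We identify $(\mu,h)$ with the map $f_{\mu,h}(x)=1-\mu h(|x|^d)$. The constants $\epsilon,\nu>0$ are small and depend only on $d$. We choose them so that for $(\mu,h)\in\Omega$ the map $f_{\mu,h}$ is concave, has negative Schwarzian derivative, and satisfies $f_{\mu,h}(\beta)=-\beta$ for some $\beta\in[1,2^{1/d}]$. By concavity it then belongs to $\K$.

For functions vanishing at $0$ and $1$ we use the norm $\|h\|=\sup_{[0,2]}|h''|$. Let $\cH^\omega$ be the set of $h\in\cH$ which extend holomorphically to $\D_3$ with $|h(X)-X|\le\epsilon/6$ there. By Montel's theorem $\cH^\omega$ is compact for the distance $\|h-\hat h\|$.

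Suppose that $f\in\U$ agrees on $[-1,1]$ with $f_{\mu,h}$, where $h\in\cH$, and that the itinerary of $1$ begins with $\sR\sL^k\sR$. Then
\begin{equation}\label{eq:murange}
2-2^{1-k}\le\mu\le2 .
\end{equation}
Indeed, if $\mu>2$, the orbit of $f(1)$ stays to the left of $-1$. If $\mu\le2$, concavity gives $1+f(x)\ge2(1+x)$ on $[-1,0]$, so that $2^k(2-\mu)\le2$.

\paragraph{Conventions.} In Sections~\ref{sec:apriori}--\ref{sec:eigen}, $w$ is a $\theta$-regular word with $k\ge k_0$, and $k_0=k_0(d)$ is as large as needed. The letter $P$ stands for any quantity of the form $\exp(Cm^{1/3})$, and may change from one occurrence to the next. We put
\[
\sigma=\exp(-m^{3/5}).
\]
Since $m\ge k_0^3$, we may assume that $P\exp(-cm^{2/3})\le\sigma$ and $C\sigma\le e^{-\sqrt m}$ for the finitely many constants that occur.

\section{A priori estimates}\label{sec:apriori}

Let $f\in\K$. For $u\in[-1,1]$ write $u_j=f^{j-1}(u)$, and let
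\[
Z=\{u\in[-1,1]:\ u_j\text{ has sign }w_j\text{ for }1\le j<m,\ \text{and }|u_m|\le1/2\}.
\]
We say that $f$ \emph{follows} $w$ if $1\in Z$. We assume this in the present section, up to and including Lemma~\ref{lem:affine}. Put $x_j=f^j(0)$, $\alpha=x_m$ and $\eta=\beta-1$. The points $x_2,\dots,x_{k+1}$ are negative and $x_{k+2}$ is positive, so \eqref{eq:K} gives
\begin{equation}\label{eq:eta}
\Lambda^{-k-1}\le\eta\le C\gamma^{-k}.
\end{equation}
In particular $\beta\le2$ and $1/\eta\le P$. By the choice of $\theta$,
\begin{equation}\label{eq:theta}
\Lambda^{4g}\le\eta^{-1/(2d-1)} .
\end{equation}

\subsection{Distance to the critical point}

\begin{lemma}\label{lem:return}
For $u\in Z$ and $1\le i<m$ we have $|u_i|^{d-1/2}\ge\eta$.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:run}
|u_i|^d\le\Lambda^{-2g}\quad\Longrightarrow\quad i+g+1<m\ \text{ and }\ w_{i+1}\dots w_{i+g+1}=\sR\sL^g .
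\end{equation}
Indeed, $\beta-u_{i+1}\le\eta+C\Lambda^{-2g}$. Hence $\beta+u_{i+1+j}\le\Lambda^j(\eta+C\Lambda^{-2g})<1/2$ for $1\le j\le g$, by \eqref{eq:K} and \eqref{eq:theta}. Thus $u_{i+1}>1/2$ and the next $g$ points are less than $-1/2$. None of these points is $u_m$, which proves \eqref{eq:run}.

Applying \eqref{eq:run} to the critical orbit and using the first half of (W2), we get
\begin{equation}\label{eq:early}
|x_n|>\Lambda^{-2g}\qquad\text{for }1\le n\le k+g .
\end{equation}

By \eqref{eq:theta} it suffices to show that $|u_i|^d\ge\eta\Lambda^{-4g}$. Suppose not. Put $y_n=f^n(u_i)$ and $\rho_n=|y_n-x_n|/(\beta+x_n)$. Since $\beta+x_2\ge\eta$, we have $\rho_2\le C\Lambda^{-4g}$.

The function $F(x)=(f(x)+\beta)/(x+\beta)$ is at least $1$ for $x\le0$. It is $C$-Lipschitz on $(-\beta,1]$, because $|f''|\le C$ on $[-\beta,-1/2]$. Therefore, for $2\le n\le k+1$ and as long as $\rho_n\le1$,
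\[
\rho_{n+1}\le\rho_n+(1+\rho_n)\left|\frac{F(y_n)}{F(x_n)}-1\right|\le\rho_n\bigl(1+C(\beta+x_n)\bigr).
\]
The numbers $\beta+x_n$ grow geometrically in this range, so their sum is at most $C$. Hence $\rho_n\le C\Lambda^{-4g}$ for $2\le n\le k+2$. Using $|f'|\le\Lambda$ for the remaining steps, we obtain
\[
|y_n-x_n|\le C\Lambda^{-3g}\qquad\text{for }1\le n\le k+g .
\]
By \eqref{eq:early}, $y_n$ and $x_n$ have the same sign for these $n$. Moreover, \eqref{eq:run} and the second half of (W2) show that $i+2<m-2k$, so $i+k+g<m$. Thus $w_{i+1}\dots w_{i+k+g}=w_1\dots w_{k+g}$, contrary to (W1).
\end{proof}

\subsection{Expansion}

For $u\in Z$ and $1\le j\le m$, we measure the derivative in the hyperbolic metric of $(-\beta,\beta)$ by
\[
a_j=\frac{|Df^{j-1}(u)|}{\beta^2-u_j^2}.
\]

\begin{lemma}\label{lem:exp}
For $u\in Z$ and $j<m$,
\begin{equation}\label{eq:step}
\frac{a_{j+1}}{a_j}\ge\max\Bigl\{1+\frac{\beta-|u_j|}4,\ c|u_j|^{-1/2}\Bigr\}.
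\end{equation}
Moreover $a_{j+k+1}\ge(1+c)a_j$ whenever $j+k+1\le m$, and
\begin{equation}\label{eq:crude}
\frac1{|u_j|}\le P\ \ (j<m),\qquad |Df^{i-j}(u_j)|\ge\frac1P\ \ (j\le i\le m),\qquad |Df^{m-1}(u)|\ge e^{cm^{2/3}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $y=|u_j|$ and $x=f(y)$. Apply (S1) to $f:(0,\beta)\to(-\beta,1)$. It gives
\[
\frac{|f'(y)|(1+\beta)}{(1-x)(\beta+x)}\ge\frac{\beta}{y(\beta-y)},
\]
and therefore
\[
\frac{a_{j+1}}{a_j}\ge\frac{\beta+y}{2y}\cdot\frac{2\beta(1-x)}{(1+\beta)(\beta-x)}
=\Bigl(1+\frac{\beta-y}{2y}\Bigr)\Bigl(1-\frac{\eta(\beta+x)}{(1+\beta)(\beta-x)}\Bigr).
\]
We have $1-x\ge cy^d$, and by Lemma~\ref{lem:return}, $\beta-x=\eta+1-x\le Cy^{d-1/2}$. So the middle expression is at least $cy^{-1/2}$. This proves \eqref{eq:step} when $y$ is less than a small constant $y_0$. For $y\ge y_0$ we have $\beta-x\ge c$ and $\beta+x\le\Lambda(\beta-y)$. The last expression is then at least
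\[
\bigl(1+\tfrac12(\beta-y)\bigr)\bigl(1-C\eta(\beta-y)\bigr)\ge1+\tfrac14(\beta-y).
\]

Suppose that $\beta-|u_l|<1/\Lambda$ for all $l=j,\dots,j+k$. Then $u_{j+1},\dots,u_{j+k+1}$ are all negative. But $u_{j+1}\ge x_2$ and $f$ increases on the negative axis, so $u_{j+k+1}\ge x_{k+2}>0$. This contradiction and \eqref{eq:step} give $a_{j+k+1}\ge(1+c)a_j$.

The first bound in \eqref{eq:crude} follows from Lemma~\ref{lem:return} and \eqref{eq:eta}. The second holds because $a_i\ge a_j$ and $\eta\le\beta^2-u_l^2\le4$ for all $l$. The third follows from $a_1\ge1/4$, $\beta^2-u_m^2\ge3/4$ and $m/k\ge m^{2/3}$.
\end{proof}

Along the critical orbit we need a finer estimate. Put $D_j=Df^{j-1}(1)$ and $D=D_m$.

\begin{lemma}\label{lem:sum}
For $2\le j\le k+1$ we have $D_j<0$ and $1/|D_j|\le C\gamma^{-j}$. Moreover
\[
\sum_{j=k+2}^m\frac1{|D_j|}\le Ck\,\eta^{1/(4d)} .
\]
\end{lemma}

\begin{proof}
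Take $u=1$ and put $b_j=\beta-|x_j|\ge\eta$. Since $a_1\ge1/(3\eta)$,
\[
\frac1{|D_j|}\le3\,\frac{a_1}{a_j}\,\frac\eta{b_j}.
\]
For $2\le j\le k+1$ we have $b_j\ge\gamma^{j-1}\eta$, and the sign of $D_j$ is read off the itinerary. This proves the first assertion.

Let $i$ be the first index in $[k+2,m]$ with $b_i<\eta^{1/2}$, if there is one. By Lemma~\ref{lem:exp}, the terms with $j<i$ (all the terms, if there is no such $i$) add up to at most $Ck\eta^{1/2}$. The terms with $j\ge i$ add up to at most $Ck\,a_1/a_i$.

If $x_i$ were negative, we would have $i>k+2$ and $b_i\ge\gamma b_{i-1}$, contradicting the choice of $i$. So $x_i>0$, and $c|x_{i-1}|^d\le1-x_i<\eta^{1/2}$. Now \eqref{eq:step} gives $a_i\ge c\eta^{-1/(4d)}a_1$.
\end{proof}

\subsection{The renormalized map}

The set $Z$ is an interval containing $1$, and it is closed by Lemma~\ref{lem:return}. Write $\varphi^{-1}(Z)=[0,X_+]$, and on this interval put
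\[
u_j(X)=f^{j-1}(\varphi(X)),\qquad G=u_m .
\]
The function $G$ is a diffeomorphism with $G(0)=\alpha$ and $|G(X_+)|=1/2$. By \eqref{eq:crude}, $|G'|\ge e^{cm^{2/3}}$ and $|u_j'|\le P|G'|$. Let $N(f)=\sup_{[0,1]}|(\varphi''/\varphi')'|$. From the formulas
\begin{equation}\label{eq:nonlin}
\frac{u_j''}{u_j'}=\frac{\varphi''}{\varphi'}+\sum_{i<j}\frac{f''}{f'}(u_i)\,u_i',\qquad
\frac{f''}{f'}(x)=\frac{d-1}x+\frac{d|x|^d}{x}\,\frac{\varphi''}{\varphi'}(|x|^d)
\end{equation}
and their derivatives, we get
\begin{equation}\label{eq:G}
|G''/G'|\le P|G'|,\qquad |(G''/G')'|\le P(1+N(f))|G'|^2 .
\end{equation}
Integrating the first inequality gives
\begin{equation}\label{eq:dist}
\bigl|\log(G'(X)/G'(0))\bigr|\le P|G(X)-\alpha| .
\end{equation}
We measure the position of $f$ in its renormalization window by
\[
\Theta=|\alpha|^{d-1}|G'(0)| .
\]

\begin{lemma}\label{lem:affine}
Suppose $0<\Theta\le5$. Then $|\alpha|\le e^{-cm^{2/3}}$ and $2|\alpha|^d<X_+$. On $[0,2]$, the function $\tp(X)=G(|\alpha|^dX)/\alpha$ satisfies
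\[
|\tp'|=\Theta(1+O(\sigma)),\qquad |\tp''/\tp'|\le\sigma,\qquad |(\tp''/\tp')'|\le\sigma(1+N(f)).
\]
If $f=f_{\mu,h}$ with $h\in\cH^\omega$, then $\tp$ extends holomorphically to $\D_4$, and there $\tp'=\tp'(0)(1+O(\sigma))$.
\end{lemma}

\begin{proof}
The bound on $\alpha$ follows from $|G'(0)|\ge e^{cm^{2/3}}$. By \eqref{eq:dist}, $G'(X)=G'(0)(1+O(\sigma))$ as long as $|G(X)-\alpha|\le11|\alpha|$. Since $2|\alpha|^d|G'(0)|\le10|\alpha|$, this condition persists up to $X=2|\alpha|^d$. The real estimates now follow from \eqref{eq:G}.

Let $h\in\cH^\omega$. For $j<m$, the map $f$ extends holomorphically to the disk $|z-x_j|<|x_j|/(2d)$, where $|f''/f'|\le C/|x_j|\le P$. Consider complex $X$ with $|X|<4|\alpha|^d$. Suppose that, for all $i\le j$, the functions $u_i$ are defined for these $X$ and satisfy $|u_i'(X)|\le2|u_i'(0)|$. Then
\[
|u_i(X)-x_i|\le8|\alpha|^dP|G'(0)|\le P|\alpha| ,
\]
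so $u_i(X)$ lies in the disk around $x_i$. Hence $u_{j+1}$ is defined, and the chain rule gives
\[
|\log(u_{j+1}'(X)/u_{j+1}'(0))|\le mP|\alpha|\le\sigma .
\]
Induction up to $j+1=m$ completes the proof.
\end{proof}

If in addition $\alpha G'(0)<0$, then $\tp$ is decreasing. We write it as
\[
\tp=1-\tm\tilde h,\qquad \tilde h(1)=1 .
\]
Then $\tm=\Theta(1+O(\sigma))$ and $\tilde h''/\tilde h'=\tp''/\tp'$. For $f=(\mu,h)\in\Omega$, Lemma~\ref{lem:affine} shows that $\tilde h\in\cH$. If $h\in\cH^\omega$, then $|\tilde h-\id|\le C\sigma$ on $\D_4$, so $\tilde h\in\cH^\omega$.

\begin{lemma}\label{lem:window}
If $f\in\K$ is renormalizable of type $w$, then $f$ follows $w$, $\alpha G'(0)<0$ and $0<\Theta\le3$. Conversely, suppose that $f\in\Omega$ follows $w$, with $\alpha G'(0)<0$, $0<\Theta\le5$ and $\tm\in[2-\nu,2]$. Then $f$ is renormalizable of type $w$, and $\cR_wf=(\tm,\tilde h)$.
\end{lemma}

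\begin{proof}
Let $f$ be renormalizable, with $I=[-r,r]$. The itinerary of $f(r)$ begins with $\sR\sL^k$, so \eqref{eq:K} gives $cr^d\le\beta-f(r)\le C\gamma^{-k}$. Thus $r<1/2$ and $f(I)\subset Z$. Next,
\[
2r\ge|G(r^d)-G(0)|\ge r^de^{cm^{2/3}},
\]
so $r\le e^{-cm^{2/3}}$. By \eqref{eq:dist}, $G'=G'(0)(1+O(\sigma))$ on $[0,r^d]$. Hence $\Theta\le r^{d-1}|G'(0)|\le3$. The sign of $G'$ follows from $G(r^d)=-r\operatorname{sgn}\alpha$.

For the converse, $(\tm,\tilde h)\in\Omega$. Take $r=\tilde\beta|\alpha|$, where $\tilde\beta=\beta(f_{\tm,\tilde h})\le2^{1/d}$. Then $f(I)\subset Z$, $f^m(I)\subset I$ and $f^m(r)=-r\operatorname{sgn}\alpha$. For $0<j<m$ the interval $f^j(I)$ is at distance at least $1/P>r$ from $0$. No smaller $r$ works, because $f_{\tm,\tilde h}\in\K$ has no fixed point in $(-\tilde\beta,0)$.
\end{proof}

\begin{corollary}\label{cor:enter}
If $f\in\U$ is infinitely renormalizable and all but finitely many of its types lie in $\W$, then $\cR^nf\in\Omega$ for all large $n$.
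\end{corollary}

\begin{proof}
By Proposition~\ref{prop:real}, Lemmas~\ref{lem:affine} and~\ref{lem:window} apply to $\cR^nf$ for all large $n$. They extend $\varphi_{n+1}$ to $[0,2]$, with nonlinearity $\varphi_{n+1}''/\varphi_{n+1}'$ at most $\sigma$. The derivative of this nonlinearity is at most $\sigma(1+N(\cR^nf))$. Here $\sigma\le\sigma_0=\exp(-k_0^{9/5})$, so iterating the last bound shows that this derivative is eventually at most $2\sigma_0$. Thus $\varphi_n=1-\mu_nh_n$ with $h_n\in\cH$ for large $n$, and $\mu_n\in[2-\nu,2]$ by \eqref{eq:murange}.
\end{proof}

\section{Fixed point reformulation}\label{sec:fixed}

Renormalization expands the parameter $\mu$ and contracts the shape $h$. We therefore treat the new parameter and the old shape as the independent variables.

\begin{theorem}\label{thm:cross}
There is $C_0=C_0(d)\ge1$ with the following property. For $w\in\W$ and $(t,h)\in\Omega$, there is exactly one $\mu=M_w(t,h)\in[2-\nu,2]$ such that $f_{\mu,h}$ is renormalizable of type $w$ with $\tm=t$. Write $H_w(t,h)=\tilde h$. Then
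\begin{equation}\label{eq:cross}
\begin{aligned}
|M_w(t,h)-M_w(\hat t,\hat h)|&\le\sigma|t-\hat t|+C_0\|h-\hat h\|,\\
\|H_w(t,h)-H_w(\hat t,\hat h)\|&\le\sigma\bigl(|t-\hat t|+\|h-\hat h\|\bigr),
\end{aligned}
\end{equation}
and the directional derivatives of $M_w$ and $H_w$ obey the same bounds.
\end{theorem}

The proof occupies Section~\ref{sec:bounds}. We record two consequences.

First, give $\Omega$ the distance $\max\{|\mu-\hat\mu|,\,4C_0\|h-\hat h\|\}$. By \eqref{eq:cross}, the map $(M_w,H_w):\Omega\to\Omega$ contracts this distance by a factor $1/2$. It preserves the compact set $[2-\nu,2]\times\cH^\omega$. A sequence $(\mu_j,h_j)$ in $\Omega$ is a renormalization orbit with types $w^j\in\W$ exactly when
\begin{equation}\label{eq:orbit}
\mu_j=M_{w^j}(\mu_{j+1},h_j),\qquad h_{j+1}=H_{w^j}(\mu_{j+1},h_j).
\end{equation}
Prescribe $h_0\in\cH^\omega$ and, for a finite sequence, the last parameter. The right-hand sides of \eqref{eq:orbit} then define a $1/2$-contraction on sequences, for the supremum distance. So \eqref{eq:orbit} has exactly one solution in $\Omega$, and all its $h_j$ belong to $\cH^\omega$.

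Second, there is an invariant cone. Consider two orbits in $\Omega$ with the same types in $\W$, and put $e_j=|\mu_j-\hat\mu_j|$ and $s_j=\|h_j-\hat h_j\|$. We say that the pair is \emph{in the cone} at time $j$ if $e_j\ge2C_0s_j$. We use the same notation for a tangent vector carried along an orbit.

\begin{lemma}\label{lem:cone}
Let $\sigma$ correspond to the type used at step $j$.
\begin{enumerate}
\item[(a)] If $e_j\ge2C_0s_j$, then $e_{j+1}\ge e_j/(2\sigma)$ and $s_{j+1}\le2\sigma e_{j+1}$. In particular the cone is forward invariant.
\item[(b)] If $e_{j+1}\le2C_0s_{j+1}$, then $s_{j+1}\le2\sigma s_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:cross}, $e_j\le\sigma e_{j+1}+C_0s_j$ and $s_{j+1}\le\sigma(e_{j+1}+s_j)$. In case (a), the first inequality gives $e_j\le2\sigma e_{j+1}$. Hence $s_j\le e_{j+1}$, and the second inequality gives $s_{j+1}\le2\sigma e_{j+1}$. Case (b) follows from the second inequality and $4C_0\sigma\le1$.
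\end{proof}

\section{Bounds in Theorem~\ref{thm:cross}}\label{sec:bounds}

Let $f=(\mu,h)\in\Omega$ follow $w$. We write $\delta$ for the derivative in a direction $(\delta\mu,\delta h)$, where $\delta h\in C^3[0,2]$ vanishes at $0$ and $1$. The variation of the map is
\[
\psi(x)=-(h\,\delta\mu+\mu\,\delta h)(|x|^d).
\]

\subsection{The critical orbit}

We have $\delta x_1=0$ and $\delta x_{j+1}=f'(x_j)\delta x_j+\psi(x_j)$. Therefore $\delta\alpha/D=\sum_{j=1}^{m-1}\psi(x_j)/D_{j+1}$. By Lemma~\ref{lem:sum},
\begin{equation}\label{eq:trans}
\frac{\delta\alpha}{D}=\tau\,\delta\mu+O(\|\delta h\|),\qquad
\tau=-\sum_{j=1}^{m-1}\frac{h(|x_j|^d)}{D_{j+1}},\qquad \frac1{2\Lambda}\le\tau\le C .
\end{equation}
For the lower bound, note that the first term of $\tau$ is at least $1/\Lambda$ and the terms with $j\le k$ are positive. The sum of the other terms tends to $0$ as $k\to\infty$, by \eqref{eq:eta}.

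Put $\omega=|\delta\alpha|+\|\delta h\|$. By \eqref{eq:trans}, $|\delta\mu|\le C\omega$. So $\psi$, $\psi'/f'$ and the variation of $f''/f'$ at a fixed point $x$ are all $O(\omega)$. Solving the recursion backwards from time $m$ and using \eqref{eq:crude}, we get
\begin{equation}\label{eq:dx}
\delta x_j=\frac{D_j}{D}\,\delta\alpha-\sum_{i=j}^{m-1}\frac{D_j}{D_{i+1}}\,\psi(x_i)=O(P\omega).
\end{equation}
Since $G'(0)=\varphi'(0)\prod_{j<m}f'(x_j)$, it follows that for $\alpha\ne0$
\begin{equation}\label{eq:dTheta}
\delta\log\Theta=(d-1)\,\delta\alpha/\alpha+O(P\omega).
\end{equation}

\subsection{The renormalized map}

Assume now that $0<\Theta\le5$ and $\alpha G'(0)<0$. For $X\in[0,2]$ and $j\le m$ put
\[
v_j(X)=u_j(|\alpha|^dX),\qquad \ell_j=\log|v_j'|,\qquad U=\max_{j,X}|\delta v_j(X)| .
\]
Then $|v_j'|\le P|\alpha|$, and
\[
\ell_j=d\log|\alpha|+\log|\varphi'(|\alpha|^dX)|+\sum_{i<j}\log|f'(v_i)| .
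\]
Differentiating gives $\delta\ell_j=d\,\delta\alpha/\alpha+O(P(\omega+U))$. On the other hand,
\[
\delta v_j(X)=\delta x_j+\int_0^X\delta\ell_j\,v_j' .
\]
Together with \eqref{eq:dx} this yields $U\le P\omega+P|\alpha|U$. As $P|\alpha|\le\sigma$, we conclude that
\begin{equation}\label{eq:dl}
U\le P\omega,\qquad \delta\ell_j=d\,\delta\alpha/\alpha+O(P\omega).
\end{equation}

We have $\tm=|\alpha|^{-1}\int_0^1e^{\ell_m}$. Using \eqref{eq:dl} and $P|\delta\alpha|\le\sigma|\delta\alpha/\alpha|$, we obtain
\begin{equation}\label{eq:dmu}
\frac{\delta\tm}{\tm}=(d-1+O(\sigma))\frac{\delta\alpha}\alpha+O(P\|\delta h\|).
\end{equation}

By \eqref{eq:nonlin}, the nonlinearity $n=\tilde h''/\tilde h'$ equals
\[
n(X)=|\alpha|^d\,\frac{h''}{h'}(|\alpha|^dX)+\sum_{j<m}\frac{f''}{f'}(v_j)\,v_j' .
\]
Since $h\in\cH$, we have $|(f''/f')'(v_j)|\le P$. So \eqref{eq:dl} gives $\sup|\delta n|\le P|\alpha|(|\delta\alpha/\alpha|+\omega)$. The function $\tilde h$ is recovered from $n$ by
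\[
\tilde h(X)=\frac{\int_0^XE}{\int_0^1E},\qquad E(X)=\exp\int_0^Xn,
\]
and $|n|\le\sigma$. Hence $\|\delta\tilde h\|\le C\sup|\delta n|$.

If $\tm\in[2-\nu,2]$, then \eqref{eq:dmu} gives $|\delta\alpha/\alpha|\le P(|\delta\tm|+\|\delta h\|)$. We insert this in the bound for $\delta n$ and in \eqref{eq:trans}, and find
\begin{equation}\label{eq:inf}
\|\delta\tilde h\|\le\sigma(|\delta\tm|+\|\delta h\|),\qquad |\delta\mu|\le\sigma|\delta\tm|+C_0\|\delta h\| .
\end{equation}
For $\delta h=0$, equations \eqref{eq:trans} and \eqref{eq:dmu} give
\begin{equation}\label{eq:rate}
\partial_\mu\tm=(d-1+O(\sigma))\,\tm\,\tau D/\alpha\ne0 .
\end{equation}

\subsection{Uniqueness of the window}

Fix $h\in\cH$, and let $Y$ be the set of $\mu\in[2-\nu,2]$ such that $f_{\mu,h}$ follows $w$. It is closed, by Lemma~\ref{lem:return} and \eqref{eq:eta}. It contains neither $2-\nu$, by \eqref{eq:murange}, nor $2$, where $f(1)=-1$ is fixed. On $Y$ we have $\partial_\mu\alpha=\tau D\ne0$. Hence $\alpha$ maps each component of $Y$ homeomorphically onto $[-1/2,1/2]$. Each component thus contains exactly one \emph{center}, that is, a parameter with kneading sequence $w\sC$.

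We use the intermediate value theorem for kneading sequences \cite[Theorem III.1.4]{CE}. It states that along a continuous curve of $C^1$ unimodal maps, every maximal sequence lying between the kneading sequences at the two ends is attained.

At $\mu=2-\nu$ the initial run of letters $\sL$ is shorter than $k$, so the kneading sequence is less than $w\sC$. At $\mu=2$ it is $\sR\sL^\infty>w\sC$. Hence a center exists. The centers form a closed set of isolated points, so there are finitely many. At each center $\partial_\mu\alpha$ has the sign of $D$, which is the orientation of the word $w$. This means that the kneading sequence passes from below $w\sC$ to above $w\sC$ as $\mu$ increases. Between two consecutive centers it would have to pass from above to below, and this would produce another center. So the center is unique, and $Y$ is an interval.

Parametrize by $|\alpha|\in(0,1/2]$ the half of $Y$ on which $\alpha G'(0)<0$. The quantity $\Theta$ tends to $0$ with $\alpha$, and exceeds $5$ at $|\alpha|=1/2$. By \eqref{eq:dTheta} it increases with $|\alpha|$ wherever $\Theta\le5$. So the set $\{0<\Theta\le4\}$ is an interval, along which $\Theta$ goes from $0$ to $4$. On this interval $\tm=\Theta(1+O(\sigma))$ is strictly monotone, by \eqref{eq:rate}. It therefore takes each value $t\in[2-\nu,2]$ exactly once. By Lemma~\ref{lem:window}, the corresponding map is renormalizable of type $w$, and every parameter of type $w$ lies in this interval. This defines $M_w(t,h)$ uniquely.

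By \eqref{eq:rate} and the implicit function theorem, $M_w$ and $H_w$ are continuously differentiable along line segments in the convex set $\Omega$. Their derivatives satisfy \eqref{eq:inf}, and integration gives \eqref{eq:cross}. This proves Theorem~\ref{thm:cross}.\qed

\section{Eigenvalue}\label{sec:eigen}

Let $f_w=(\mu_w,h_w)\in[2-\nu,2]\times\cH^\omega$ be the fixed point of the contraction $(M_w,H_w)$. Then $\cR_wf_w=f_w$, and $|h_w-\id|\le C\sigma$ on $\D_4$.

Consider any map in $[2-\nu,2]\times\cH^\omega$ which is renormalizable of type $w$. The proof of Lemma~\ref{lem:affine} expresses $\tp$ on $\D_4$ as a finite composition of holomorphic maps, each evaluated on a compact subset of its domain. Also $\alpha\ne0$. So $\cR_w$ is real analytic from a neighborhood of this map in $\A$ to the bounded holomorphic functions on $\D_{7/2}$. By Montel's theorem its derivative is a compact operator on the tangent space of $\A$.

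Let $L=D\cR_w(\varphi_w)$. In the coordinates $v=(\delta\mu,\delta h)$, put $e(v)=|\delta\mu|$ and $s(v)=\|\delta h\|$. Then $e+s$ is a norm, dominated by the norm of $\A$, and Lemma~\ref{lem:cone} applies to the iterates of $L$.

\begin{proposition}\label{prop:eigen}
Outside the closed disk of radius $3\sigma$, the spectrum of $L$ consists of one simple real eigenvalue $\lambda_w$. It satisfies $\lambda_w\ge1/(2\sigma)$ and
\[
\lambda_w=(d-1)\,\mu_w\,\tau\,|\alpha_w|^{-d}\,(1+O(\sigma)).
\]
\end{proposition}

\begin{proof}
The vector $(1,0)$ lies in the cone, so the spectral radius of $L$ is at least $1/(2\sigma)$. Let $E\ne0$ be the real spectral subspace of the eigenvalues of modulus greater than $3\sigma$. It has finite dimension, and $L$ is invertible on it.

Suppose $\dim E\ge2$. For each $n$ there is then a nonzero $v\in E$ with $e(L^nv)=0$. The vector $L^nv$ is outside the cone, and by invariance so are $v,\dots,L^{n-1}v$. Lemma~\ref{lem:cone}(b) gives $(e+s)(L^nv)\le(2\sigma)^n(e+s)(v)$. This is impossible on $E$ when $n$ is large. So $E$ is a line, spanned by an eigenvector $v$ with real eigenvalue $\lambda_w$, and $|\lambda_w|\ge1/(2\sigma)$.

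By Lemma~\ref{lem:cone}(b), the vector $v$ lies in the cone. By (a), $s(v)\le2\sigma e(v)$. Theorem~\ref{thm:cross} now gives
\[
\delta\mu=\partial_tM_w\,\lambda_w\,\delta\mu+O(\sigma|\delta\mu|).
\]
Hence $\lambda_w=(1+O(\sigma))\,\partial_\mu\tm$.

At the fixed point,
\[
\mu_w=\tm=\Theta(1+O(\sigma))=\mu_wh_w'(0)|\alpha_w|^{d-1}|D|\,(1+O(\sigma)).
\]
Moreover $h_w'(0)=1+O(\sigma)$, and $\alpha_wD>0$ because $\alpha_wG'(0)<0$. Thus $D/\alpha_w=|\alpha_w|^{-d}(1+O(\sigma))$. The formula for $\lambda_w$, and with it the sign of $\lambda_w$, follows from \eqref{eq:rate}.
\end{proof}

\section{Results}\label{sec:results}

\noindent\textit{Proof of Theorem~\ref{thm:univ}(i) and (ii).}
By Corollary~\ref{cor:enter}, both orbits lie in $\Omega$ from some time on. Suppose that $e_j>2C_0s_j$ at such a time. Then $e_n\to\infty$ by Lemma~\ref{lem:cone}(a), which is absurd since $e_n\le\nu$. So $e_j\le2C_0s_j$ for all large $j$, and Lemma~\ref{lem:cone}(b) gives $s_{j+1}\le e^{-\sqrt{m_j}}s_j$. Since $\|\varphi_n-\hat\varphi_n\|_{C^2[0,1]}\le C(e_n+s_n)$, this proves (i).

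If $q_\mu$ has types $w^j\in\W$, then all its renormalizations lie in $\Omega$. This follows by induction from \eqref{eq:murange} and Lemmas~\ref{lem:affine} and~\ref{lem:window}. So (ii) is the existence and uniqueness of the solution of \eqref{eq:orbit} with $h_0=\id$.\qed

\medskip
\noindent\textit{Proof of Theorem~\ref{thm:main}.}
Part (i) is proved in Appendix~\ref{app:count}. The fixed point and its analytic extension were obtained in Section~\ref{sec:eigen}. Any other fixed point $f\in\U$ is infinitely renormalizable with types $w,w,\dots$. By Theorem~\ref{thm:univ}(i) it agrees with $f_w$ on $[-1,1]$, and so $f=\cR_wf=\cR_wf_w=f_w$. This proves (ii). Part (iii) follows from Section~\ref{sec:eigen}.

As $k\to\infty$ we have $\mu_w\to2$ by \eqref{eq:murange}, and $h_w\to\id$. So for each fixed $j\ge2$ we have $x_j\to-1$ and $D_j\to-(2d)^{j-1}$. By Lemma~\ref{lem:sum} and dominated convergence,
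\[
\tau\longrightarrow\sum_{j\ge1}(2d)^{-j}=\frac1{2d-1}.
\]
Part (iv) now follows from Proposition~\ref{prop:eigen}.\qed

\medskip
\noindent\textit{Proof of Theorem~\ref{thm:univ}(iii).}
The parameter $\mu^{(n)}$ is given by the unique solution of \eqref{eq:orbit} with $h_0=\id$ and $\mu_n=2$. Write $z_j^n=\cR^jq_{\mu^{(n)}}$ for $0\le j\le n$. We apply Lemma~\ref{lem:cone} to three comparisons.
\begin{itemize}
\item Compare with the constant orbit $f_w$. Before the pair enters the cone, its distance decays geometrically. Afterwards it grows geometrically and stays bounded. So $z_j^n$ is within $C(2^{-j}+2^{j-n})$ of $f_w$.
\item Compare with the orbit of $q_{\mu^{(\infty)}}$. This pair starts in the cone. So for fixed $j$, $z_j^n\to\cR^jq_{\mu^{(\infty)}}$ as $n\to\infty$.
\item Compare the orbits $z^n$ and $z^{n'}$, aligned at their last points. At that time $e=0$, so the pair is never in the cone with $e>0$. Hence for fixed $i$, the sequence $z^n_{n-i}$ is Cauchy. Call its limit $z^*_i$. By \eqref{eq:orbit}, $\cR^iz_i^*$ has parameter $2$.
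\end{itemize}
The corresponding functions $\varphi$ are uniformly bounded on $\D_4$. By the two-constants theorem these statements also hold in $\A$, with $1/2$ replaced by another rate less than $1$.

The fixed point is hyperbolic. So its local stable manifold in $\A$ is the zero set of an analytic function $y$ with nonzero differential. The function $y\circ\cR_w$ vanishes on this set, and hence
\[
y\circ\cR_w=\lambda_w\,y\,e^{\xi}
\]
near $f_w$, with $\xi$ Lipschitz and $\xi(f_w)=0$. Fix $N$ large. For $n>2N$,
\[
y(z^n_{n-N})=\lambda_w^{n-2N}\,y(z_N^n)\exp\sum_{j=N}^{n-N-1}\xi(z_j^n).
\]
The sum converges as $n\to\infty$, by dominated convergence from each of its two ends. The left side tends to $y(z_N^*)$. This is nonzero, because orbits on the local stable manifold stay near $f_w$ and $\mu_w<2$. So $\lambda_w^ny(z_N^n)$ has a finite nonzero limit.

Finally, the function $\mu\mapsto y(\cR^Nq_\mu)$ is analytic near $\mu^{(\infty)}$ and vanishes there. Its derivative at that point is nonzero. Indeed, the vector $(1,0)$ lies in the cone, so its images grow and cannot be tangent to the stable manifold. Thus $\lambda_w^n(\mu^{(n)}-\mu^{(\infty)})$ has a finite nonzero limit.\qed

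\medskip
\noindent\textit{Proof of the claim in Remark~\ref{rem:EEW}.}
Let $w=\sR\sL^k$ with $k=m-2$ large. The bound \eqref{eq:murange} and the upper bound in \eqref{eq:eta} hold as before. Apart from these, regularity was used only to prove Lemmas~\ref{lem:return}--\ref{lem:sum} and a lower bound for $|x_j|$ which is uniform over the maps following $w$.

For $u\in Z$ and $j<m$ we now have $u_{j+1}\le1/2$, so $|u_j|\ge c$. This gives the lower bound and Lemma~\ref{lem:return}, and hence \eqref{eq:step}. The numbers $\beta-|u_j|$ grow by a factor at least $\gamma$ at each step up to $j=m-1$, and $\beta-|u_m|\ge1/2$. Therefore $|Df^{i-j}(u_j)|\ge c$ and $|Df^{m-1}(u)|\ge ca_1\ge c\gamma^m$, which gives \eqref{eq:crude}. In Lemma~\ref{lem:sum} the tail is the single term $1/|D_m|\le C\eta$. The rest of the proof is unchanged.\qed

\appendix
\section{Proof of the real bounds}\label{app:real}

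We follow the shortest interval argument of \cite{Su} and \cite[Chapter VI]{dMvS}. Let $f\in\U$ be infinitely renormalizable. In the coordinates of $f$, let $I=[-r,r]$ be the interval of the $n$-th renormalization. Let $p$ be its period, and put $J_j=f^j(I)$ for $1\le j\le p$.

The intervals $J_j$ have disjoint interiors, and $J_p\subset I$ contains $0$ in its interior. Their union decreases with $n$. It contains neither $\beta$ nor the fixed point $-\beta$, so it stays a definite distance away from both. We take $n$ large.

\emph{Monotone branches.} For $1\le s\le p$, let $T_s\supset J_1$ be the maximal interval on whose interior $f^{s-1}$ has no critical point. We claim that on each side of $J_s$, the interval $f^{s-1}(T_s)$ either reaches $\pm\beta$ or contains one of $J_1,\dots,J_{s-1}$. Indeed, an endpoint of $T_s$ other than $\pm\beta$ is mapped to $0$ by some $f^i$ with $i\le s-2$. On that side of $J_{i+1}$, the interval $f^i(T_s)$ then contains half of $I$. This half is mapped by $f^{s-1-i}$ onto $J_{s-1-i}$.

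\emph{Space around $I$.} Let $J_s$ be the shortest of the intervals, so that $|J_s|\le2\beta/p$. Let $\hat J$ be the concentric open interval of three times its length. It lies in $f^{s-1}(T_s)$ and contains no other $J_i$. By (S1), its preimage in $T_s$ extends at least $|J_1|/3$ to the left of $J_1$. Pulling back once more by $f$, we obtain an interval $(-r',r')$ with
\[
1-f(r')\ge\tfrac43(1-f(r)).
\]
The map $f^s$ sends $(-r',r')$ into $\hat J$, and $0$ is its only critical point there. Suppose that $(-r',r')$ contained some $J_i$ with $i<p$. Since $0\in f^{p-i}(J_i)$, we would have $s\le p-i$. Then $J_{i+s}\subset\hat J$, a contradiction. Hence
\[
t:=\min_{0<i<p}\ \max_{x\in J_i}|x|\ \ge\ r' .
\]
The ratio $r'/r$ is bounded away from $1$ by a constant depending on $f$. Some $J_i$ with $i<p$ lies in the interval of the previous renormalization, so $r\to0$ as $n\to\infty$. As $1-f(x)\sim|\varphi'(0)||x|^d$ near $0$, it follows that for large $n$
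\[
t\ge(1+\kappa)r,\qquad\text{where }1+\kappa=(5/4)^{1/d}.
\]

\emph{Nonlinearity.} Let $F=f^{p-1}$. By the first step, $F(T_p)\supset(-t,t)$. By (S2), $|F''|/F'^2\le2/(\kappa r)$ on $J_1$. So $\log|F'|$ varies by at most $4/\kappa$ on $J_1$, and $|F''/F'|\le C/|J_1|$ there.

Put $\alpha=f^p(0)$. The map $\cR^nf$ has $\beta_n=r/|\alpha|$ and $\varphi_n(X)=\alpha^{-1}F(\varphi(|\alpha|^dX))$. Since $|J_1|\sim|\varphi'(0)|r^d$, for large $n$ we get
\[
|\varphi_n''/\varphi_n'|\le C,\qquad \max|\varphi_n'|\le C\min|\varphi_n'|\qquad\text{on }[0,\beta_n^d].
\]
Moreover $\varphi_n(1)<0$, since otherwise $[0,1]$ would be invariant and $\cR^nf$ would not be renormalizable. So $\max|\varphi_n'|\ge1$. Hence $1+\beta_n\ge\beta_n^d/C$, which gives $\beta_n\le C$.

\emph{Repulsion from the fixed point.} Pull back $(-t,t)$ by $F|_{T_p}$ and then by $f$, obtaining $(-t',t')$. The map $f^p$ has a critical point in each $J_i$ with $i<p$, and none in $(-t',t')\setminus\{0\}$. Hence $t'\le t$.

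Rescale by $\alpha$, keeping the names $t$ and $t'$, and write $\beta$ for $\beta_n$. Then $\cR^nf$ extends to an increasing diffeomorphism from $(-t',0)$ onto $(-t,1)$, and $t\ge(1+\kappa)\beta$. For $x\in(-\beta,0)$ put $a=x+\beta$ and $b=\cR^nf(x)+\beta$. By (S1), applied with $J=(-\beta,x)$, and since $t'\le t$,
\[
\frac{(1+t)\,b}{(t-\beta)(1+\beta-b)}\ge\frac{t'a}{(t'-\beta)(\beta-a)}\ge\frac{ta}{(t-\beta)(\beta-a)} .
\]
Solving for $b$ gives
\[
\frac ba\ge\frac{(1+\beta)t}{\beta(1+t)}=1+\frac{t-\beta}{\beta(1+t)}\ge1+c .
\]
All the final constants depend only on $d$. This proves Proposition~\ref{prop:real}.\qed

\section{Counting regular words}\label{app:count}

There are at least $c2^m/m$ admissible words of order $m$. So it suffices to show that $O(2^mm^{-1-\theta/4})$ of them lie outside $\W$. For $m\ge3$ an admissible word begins with $\sR\sL$. Let $k$ be the length of its first run of letters $\sL$. By maximality it has no longer run. Put $k_1=\lfloor(1-\theta/4)\log_2m\rfloor$, and take $m$ so large that $k_1\ge k_0$.

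A word with $k\le k_1$ does not contain $\sL^{k_1+1}$. Cutting it into disjoint blocks of length $k_1+1$, we see that the number of such words is at most
\[
2^m\bigl(1-2^{-k_1-1}\bigr)^{\lfloor(m-1)/(k_1+1)\rfloor}\le2^m\exp\bigl(-cm^{\theta/4}/\log m\bigr).
\]
The number of words with $k>m^{1/3}$ is at most $2^{m-m^{1/3}}$. Both numbers are negligible.

Now let $k_1<k\le m^{1/3}$, so that (W3) holds. If (W1) fails, the second occurrence of the block begins with $\sR$, so it starts after the prefix $\sR\sL^k$. Each of its $k+g$ letters is determined by an earlier letter. There are at most $m$ starting positions, hence at most $m2^{m-2k-g}$ such words. If (W2) fails, a block $\sL^g$ occupies one of $O(k)$ positions, all disjoint from the prefix. There are $O(k2^{m-k-g})$ such words.

Summing over $k>k_1$, we obtain the total
\[
O\bigl(2^mm^{1-(2+\theta)(1-\theta/4)}\bigr)+O\bigl(2^mm^{-(1+\theta)(1-\theta/4)}\log m\bigr)=O\bigl(2^mm^{-1-\theta/4}\bigr).
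\]
This proves Theorem~\ref{thm:main}(i).\qed

\end{document}
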